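\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\title[Linear spaces on random hypersurfaces]{On the Hasse principle for linear spaces on random hypersurfaces and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\B#1{\mathbf{#1}}
\def\cal#1{\mathcal{#1}}
\def\D{\,\mathrm{d}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\diag}{diag}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\begin{abstract}
Fix $m\ge2$ and degrees $d_1,\dots,d_R\ge4$. We show that almost all complete intersections of this multidegree satisfy the Hasse principle for linear spaces of dimension $m$, as soon as the variety parametrising these spaces is Fano. The space that we find has a discriminant of the predicted size. In particular, a positive proportion of the hypersurfaces of degree $d\ge4$ in more than $d(d+1)/2$ variables contain a rational line.
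\end{abstract}

\maketitle

\section{Introduction}

Let $\B F=(F_1,\dots,F_R)$ be a system of forms in $\Z[x_1,\dots,x_s]$ of degrees $d_1,\dots,d_R$, and let $m\ge2$. The vector space with basis $\B x_1,\dots,\B x_m$ lies on the variety $\B F=\B 0$ when
\begin{align}\label{1.1}
 F_i(\B x_1t_1+\dots+\B x_mt_m)=0\quad\text{identically in $t_1,\dots,t_m$}\qquad(1\le i\le R).
\end{align}
Thus $m=2$ corresponds to projective lines. Put
\begin{align*}
 r(d)=\binom{m+d-1}{d},\quad \kappa(d)=\binom{m+d-1}{d-1},\quad r=\sum_{i=1}^R r(d_i),\quad \kappa=\sum_{i=1}^R\kappa(d_i).
\end{align*}
Since $d\,r(d)=m\kappa(d)$, the system \eqref{1.1} consists of $r$ equations of total degree $m\kappa$. For a single form $F$ of degree $d$, Brandes counted its solutions by the circle method when $s-\dim\sing F>2^dr(d-1)$; see \cite{FRF} and the account in \cite{disc}. In \cite{disc} she also prescribed the discriminant of the lattice spanned by the $\B x_i$, as a step towards counting the linear spaces themselves.

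The geometry points to a much smaller threshold. For general $\B F$ the spaces in question are parametrised by a smooth subvariety of the Grassmannian with canonical bundle $\cal O(\kappa-s)$, see \cite{DM}. This variety is Fano when $s>\kappa$, and a conjecture of Colliot-Th\'el\`ene \cite{CT} then predicts that the Brauer--Manin obstruction decides whether it has a rational point. The same threshold emerges from a heuristic count. Write $\cal D(L)$ for the discriminant, that is the covolume, of $L\cap\Z^s$. There are about $B^s$ rational spaces $L$ with $\cal D(L)\le B$, and a system with coefficients of size $A$ ought to vanish on $L$ with probability about $A^{-r}\cal D(L)^{-\kappa}$. For $s>\kappa$ one therefore expects the first space to appear when $B$ is about $A^{r/(s-\kappa)}$, whereas for $s<\kappa$ one expects almost no system to contain any.

Our purpose is to confirm the first prediction for almost all systems. Let $\cal V$ be the lattice of all integral systems of the given degrees, let $\nu$ be its rank, and let $|\B F|$ be the euclidean norm of the coefficient vector. Densities are taken with respect to the sets $|\B F|\le A$ as $A\to\infty$. We call $\B F$ \emph{locally soluble} if it vanishes on an $m$-dimensional space over $\R$ and over every $\Q_p$. Let $\sigma_\infty$ be the proportion of real systems in the unit ball that vanish on such a space over $\R$, and let $\sigma_p$ be the corresponding Haar measure in $\cal V\otimes\Z_p$.

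\begin{thm}\label{T1.1}
Let $m\ge2$, and suppose that either
\begin{enumerate}[(i)]
\item $d_1,\dots,d_R\ge4$ and $s>\kappa$, or
\item $d_1,\dots,d_R\ge3$ and $s>\kappa+m$.
\end{enumerate}
Then the locally soluble systems that do not vanish on a rational space of dimension $m$ have density zero. The systems that do vanish on such a space have density
\begin{align*}
 \sigma_\infty\prod_{p\text{ prime}}\sigma_p>0.
\end{align*}
\end{thm}

Case (i) is the whole Fano range. For lines on a hypersurface of degree $d\ge4$ it reads $s>d(d+1)/2$. In degree ten, for instance, $56$ variables suffice for almost all forms, while the bound quoted above exceeds $10^5$. For lines on cubic hypersurfaces, case (ii) requires $s\ge9$. We also obtain the predicted size of the solution.

\begin{thm}\label{T1.2}
Assume the hypotheses of Theorem~\ref{T1.1}, and let $\xi(A)\to\infty$. Then all but $o(A^\nu)$ of the locally soluble systems with $|\B F|\le A$ vanish on a rational space $L$ of dimension $m$ with
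\begin{align*}
 \cal D(L)\le\xi(A)A^{r/(s-\kappa)}.
\end{align*}
When $s\ge\kappa+r$ this is best possible: only $o(A^\nu)$ systems with $|\B F|\le A$ vanish on such a space with $\cal D(L)\le\xi(A)^{-1}A^{r/(s-\kappa)}$.
\end{thm}

Theorem~\ref{T1.1} is the analogue for linear spaces of a conjecture of Poonen and Voloch \cite{PV} on rational points of Fano hypersurfaces. That conjecture was proved by Browning, Le Boudec and Sawin \cite{BLS}, apart from the case of cubic surfaces, which was recently settled by Browning and Zanoli \cite{BZ}. The second assertion of Theorem~\ref{T1.2} is modelled on a theorem of Le Boudec \cite{LB}. For recent work on lines on individual cubic hypersurfaces and intersections of two quadrics, see Browning, Chan and Rome \cite{BCR}. We leave open the strip $\kappa<s\le\kappa+m$ when one of the forms is cubic, and we do not estimate the rate at which the exceptional proportion decays.

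As in \cite{BD} and \cite{BLS}, we compute a variance by counting the systems that pass through one or two given solutions. This requires the lattice of such systems to be spanned by vectors shorter than $A$, and in \cite{BLS} these vectors are built from short linear forms. Two new obstacles arise for linear spaces. First, when $R=1$ and $s=\kappa+1$, the linear equations of a typical space of discriminant $A^r$ have coefficients of size about $A^{m/d}$, which may be far larger than $A$. We show that its \emph{quadratic} equations are nonetheless very short (Theorem~\ref{T3.1}). The proof is a deletion--contraction argument for bilinear exponential sums, and rests on a positivity that is familiar from the theory of analytic rank \cite{lovett}. Secondly, two distinct spaces may meet, and for such pairs we have no control on the successive minima. We get around this by constructing many short forms that vanish on the first space and have distinct restrictions to the second (Lemma~\ref{L4.2}).

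After some preliminaries in \S2, these two steps occupy \S3 and \S4. The variance is estimated in \S5, and the proofs are completed in \S6.

Throughout, statements involving $\eps$ are asserted for every $\eps>0$. We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. Implied constants may depend on $s$, $m$, the degrees and $\eps$.

\section{Lattices of forms}

We write $\lambda(\Lambda)$ for the last successive minimum of a lattice $\Lambda$, and $\Lambda_\R$ for its real span. Suppose that $\Lambda$ has rank $n$ and minima $\lambda_1,\dots,\lambda_n$. We use freely that $\prod\lambda_i\asymp\det\Lambda$, that $\Lambda$ has a basis with lengths $\asymp\lambda_i$, and that it has $\asymp\prod\max\{1,T/\lambda_i\}$ points of norm at most $T$. In particular it has a fundamental domain of diameter $O(\lambda(\Lambda))$. Hence for a fixed Schwartz function $f$, any $z\in\Lambda_\R$ and $A\ge\lambda(\Lambda)$ we have
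\begin{align}\label{2.1}
 \sum_{x\in\Lambda}f\Big(\frac{x+z}{A}\Big)=\frac{A^n}{\det\Lambda}\Big(\int_{\Lambda_\R}f+O_f\big(\lambda(\Lambda)/A\big)\Big).
\end{align}
On pairing $x$ with $-x$ one sees that, for every vector $z$,
\begin{align}\label{2.2}
 \sum_{x\in\Lambda}e^{-\pi|x+z|^2/A^2}\ge e^{-\pi|z|^2/A^2}\sum_{x\in\Lambda}e^{-\pi|x|^2/A^2}.
\end{align}
Finally, if $M$ is an integer matrix of full row rank whose image has index $\iota$, then its integral kernel has determinant
\begin{align}\label{2.3}
 \det(MM^t)^{1/2}/\iota.
\end{align}

We need two counting estimates. Both use the following observation. If a space $L$ of dimension $j$ is spanned by integer vectors of length $O(P)$, then $\cal D(L)\ll P^j$, and $L$ contains $O(P^j/\cal D(L))$ integer vectors of length $O(P)$.

\begin{lem}\label{L2.1}
Let $1\le j<n$. The number of integer $l\times n$ matrices with entries $O(P)$ whose row space $L$ has dimension $j$ and satisfies $T\le P^j/\cal D(L)<2T$ is $O(P^{jn}T^{l-n})$. There are no such matrices unless $T\gg1$.
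\end{lem}

\begin{proof}
By Schmidt \cite{schmidt}, there are $O(B^n)$ subspaces of $\Q^n$ of dimension $j$ with $\cal D(L)\le B$. Thus there are $O((P^j/T)^n)$ choices for $L$, and then $O(T)$ choices for each row.
\end{proof}

The \emph{index} of an integer $m\times n$ matrix of rank $m$ is the greatest common divisor of its maximal minors. It is the index of the row lattice in $L\cap\Z^n$, and also that of the column lattice in $\Z^m$. For $n>m$, Lemma~\ref{L2.1} shows that
\begin{align}\label{2.4}
 \#\{\text{matrices with entries $O(P)$ and index at least $T$}\}\ll P^{mn}T^{m-n}.
\end{align}

\begin{lem}\label{L2.2}
The identity $y_1z_1+\dots+y_{m+1}z_{m+1}=0$ has $O(P^{m(m+1)+\eps})$ solutions in integral linear forms $y_i,z_i$ in $m$ variables with coefficients $O(P)$.
\end{lem}

\begin{proof}
The coefficients form an $m\times(2m+2)$ matrix whose row space $L$ is totally isotropic for a split quadratic form. Let $j\le m$ be its dimension, where we may assume $j\ge1$. The isotropic spaces of dimension $j$ form a flag variety whose anticanonical class is $2m+1-j$ times the Pl\"ucker class. Franke, Manin and Tschinkel \cite{FMT} showed that a flag variety has $O(B^{1+\eps})$ rational points of anticanonical height at most $B$. Hence the spaces with $B\le\cal D(L)<2B$ contribute $O(B^{2m+1-j+\eps}(P^j/B)^m)$ solutions. As $B\ll P^j$, the total is $O(P^{j(2m+1-j)+\eps})$, and this is largest for $j=m$.
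\end{proof}

Let $S_d$ and $S_d'$ be the lattices of integral forms of degree $d$ in $x_1,\dots,x_s$ and in $t_1,\dots,t_m$, respectively. For a rational space $L$, let $I(L)\subset\Q[\B x]$ be its ideal and put $I_d(L)=I(L)\cap S_d$. Recall that $\det I_1(L)=\cal D(L)$. An $m\times s$ matrix $X$ with row space $L_X$ defines the restriction map
\begin{align*}
 \rho_X(F)=F(\B tX).
\end{align*}
We call $X$ \emph{primitive} if it is integral of rank $m$ and index one. In that case $\rho_X\colon S_d\to S_d'$ is surjective with kernel $I_d(L_X)$. If $L$ has dimension $m$, we may take for $X$ a reduced basis of $L\cap\Z^s$. Dividing the rows by their lengths leaves a matrix with singular values $\asymp1$, so that \eqref{2.3} gives
\begin{align}\label{2.5}
 \det I_d(L)\asymp\cal D(L)^{\kappa(d)}.
\end{align}

Let $\cal B$ be the compact set of real $m\times s$ matrices whose singular values lie in $[1/2,1]$, and let $\cal X(P)$ be the set of primitive matrices in $P\cal B$. For $X\in\cal X(P)$ we have $2^{-m}P^m\le\cal D(L_X)\le P^m$, and
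\begin{align}\label{2.6}
 \text{each $g\in S_d'$ equals $\rho_X(G)$ for a real form $G$ with $|G|\ll|g|P^{-d}$.}
\end{align}
Let $\cal P=\prod_p\cal P_p$, where $\cal P_p$ is the set of $m\times s$ matrices over $\Z_p$ of rank $m$ modulo $p$. This set has positive Haar measure. By \eqref{2.4} and an elementary sieve, the points $(X/P,X)$ with $X\in\cal X(P)$, each given the weight $P^{-ms}$, equidistribute in $\cal B\times\cal P$ with respect to the product of Lebesgue and Haar measure.

\section{The quadratic equations of a typical space}

In this section we prove the following.

\begin{thm}\label{T3.1}
Suppose that $m\ge2$ and $s>\binom{m+3}{3}$. Then $\lambda(I_2(L_X))\le P^{2/s+\eps}$ for all but $o(P^{ms})$ of the matrices $X\in\cal X(P)$.
\end{thm}

Put $b=r(2)=m(m+1)/2$ and $H=\lceil P^{2/s}\rceil$. We regard the columns of $X$ as linear forms $y_1,\dots,y_s\in S_1'$, so that $\rho_X(F)=F(y_1,\dots,y_s)$. We choose them independently at random, giving $y=\sum a_it_i$ a probability proportional to $\prod_i\max\{0,2P-|a_i|\}$. Every element of $\cal X(P)$ then has probability $\asymp P^{-ms}$. Moreover, every character of $S_1'$ has non-negative mean value. We use the Fej\'er kernel
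\begin{align*}
 K(\alpha)=\sum_{|a|<H}\frac{H-|a|}{H^2}\,e(a\alpha),
\end{align*}
which satisfies $0\le K\le1$. For $\beta\in\mathrm{Hom}(S_2',\T)\cong\T^b$ define
\begin{align*}
 \psi(\beta)=\E\,e(\beta(y_1y_2)),\qquad\Psi(\beta)=\frac1H\sum_{a=1}^{H-1}\psi(a\beta).
\end{align*}
Both functions take values in $[0,1]$.

\begin{lem}\label{L3.2}
For $n\le s$ and every $\beta$ we have
\begin{align*}
 p_n(\beta):=\E\prod_{1\le i<j\le n}K(\beta(y_iy_j))\ll\sum_{0\le t\le n/2}\Psi(\beta)^tH^{-\binom{n-2t}{2}}.
\end{align*}
\end{lem}

\begin{proof}
For a simple graph $G$ on a subset of $\{1,\dots,n\}$, let $p(G)$ be the mean value of the product of $K(\beta(y_iy_j))$ over its edges. We claim that for every edge $ij$ one has
\begin{align}\label{3.1}
 p(G)\le H^{-1}p(G-ij)+2\Psi(\beta)\,p(G-\{i,j\}),
\end{align}
where the first graph lacks the edge and the second lacks both of its vertices.

Expand the kernel attached to $ij$. Its constant term gives the first summand. For a term with $a\ne0$, fix all variables except $y=y_i$ and $z=y_j$. Let $f(y)$ and $g(z)$ be the products over the other edges at $i$ and at $j$, so that $0\le f,g\le1$. Since $f$ is a non-negative combination of characters, the mean value over $y$ of $f(y)e(a\beta(yz))$ is non-negative for every $z$. The mean value over $z$ of $e(a\beta(yz))$ is also non-negative for every $y$. Hence
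\begin{align*}
 \E_{y,z}\,f(y)g(z)e(a\beta(yz))\le\E_{y,z}\,f(y)e(a\beta(yz))\le\psi(a\beta).
\end{align*}
We multiply by the factors that involve neither $y$ nor $z$, average, and sum over $a$. This yields \eqref{3.1}.

Now start from the complete graph and apply \eqref{3.1} until no edges remain. This produces $O(1)$ terms. If a term arises by removing $t$ pairs of vertices, then each of the $\binom{n-2t}{2}$ edges between the surviving vertices has contributed a factor $H^{-1}$.
\end{proof}

Let $W$ be the matrix with columns $y_1,\dots,y_{m+1}$. We call $W$ \emph{regular} if its least singular value is at least $P/\log P$ and its index is at most $\log P$. By \eqref{2.4} this happens with probability $1-o(1)$. Put
\begin{align*}
 g_W(\beta)=\prod_{1\le i\le j\le m+1}K(\beta(y_iy_j)).
\end{align*}

\begin{lem}\label{L3.3}
For $0\le t\le m+1$ and every regular $W$ we have
\begin{align*}
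 \int_{\T^b}\Psi^t\D\beta\ll P^{-mt+\eps}\qquad\text{and}\qquad\int_{\T^b}\Psi^{m+1}g_W\D\beta\ll H^{-b}P^{-2b+\eps}.
\end{align*}
\end{lem}

\begin{proof}
Let $Y$ be a sum of $m+1$ products of two random linear forms, all of them independent. By orthogonality and Lemma~\ref{L2.2},
\begin{align}\label{3.2}
 \max_{f\in S_2'}\mathrm{Prob}(Y=f)=\int_{\T^b}\psi^{m+1}\D\beta\ll P^{-m(m+1)+\eps}.
\end{align}
By convexity, $\Psi(\beta)^{m+1}\le H^{-1}\sum_a\psi(a\beta)^{m+1}$. As $\beta\mapsto a\beta$ preserves measure, the first bound follows for $t=m+1$, and then for smaller $t$ by H\"older's inequality.

For the second bound fix $1\le a<H$ and put $n=\binom{m+2}{2}$. On expanding $g_W$ we find that
\begin{align*}
 \int_{\T^b}\psi(a\beta)^{m+1}g_W(\beta)\D\beta\le H^{-n}\sum_c\mathrm{Prob}\big(aY+c(W)=0\big).
\end{align*}
Here $c$ runs over the integral quadratic forms in $m+1$ variables with coefficients less than $H$ in modulus, and $c(W)=c(y_1,\dots,y_{m+1})\in S_2'$. A form $c$ contributes only if
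\begin{align*}
 |c(W)|\ll aP^2\qquad\text{and}\qquad c(W)\equiv0\pmod a.
\end{align*}
Since $W$ is regular, the linear map $c\mapsto c(W)$ has least singular value $\gg P^{2-\eps}$, and its image has index $O(P^\eps)$. The first condition therefore puts $c$ within $O(aP^\eps)$ of a subspace of codimension $b$, and so into one of $O((H/a)^{n-b}P^\eps)$ cubes of side $a$. The second condition has $O(a^{n-b}P^\eps)$ solutions in each cube. Thus $O(H^{n-b}P^\eps)$ forms contribute, and \eqref{3.2} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3.1}]
We first note that for $0\le t\le m$ the hypothesis on $s$ implies
\begin{align}
 \binom{s-2t}{2}-b&\ge\frac s2\,m(m+1-t),\label{3.3}\\
 \binom{s-2m-2}{2}\ge b,\qquad&\binom{s-m-1-2t}{2}\ge b(m+1-t).\label{3.4}
\end{align}
Indeed, twice the difference of the two sides of \eqref{3.3} is
\begin{align*}
 s\big(s-1-m(m+1)+(m-4)t\big)+2t(2t+1)-m(m+1).
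\end{align*}
We have $s\ge m(m+1)$, and the large bracket is at least $1$ unless $(m,s,t)=(2,11,2)$. In that case the whole expression equals $14$. For \eqref{3.4}, put $s'=s-3m-1$. Then $s'\ge m+2$ and $2s'\ge b$. The first inequality is now clear, and the second follows from $\binom{s'+2u}{2}\ge\binom{s'}{2}+2us'$ with $u=m-t$.

Let $Z(X)$ be the number of forms $q\in S_2$ with $\rho_X(q)=0$ and coefficients at most $H/2$ in modulus, and put $n=\binom{s+1}{2}$. By orthogonality,
\begin{align}\label{3.5}
 H^{-n}Z(X)\ll\int_{\T^b}\prod_{1\le i\le j\le s}K(\beta(y_iy_j))\D\beta.
\end{align}
We average this over those $X$ for which $W$ is regular, and divide the range of integration according to the size of $\Psi$.

Where $\Psi\le H^{-b}$, we bound the average of the integrand by $p_s(\beta)$ and apply Lemma~\ref{L3.2}. By \eqref{3.3} and Lemma~\ref{L3.3}, each term with $t\le m$ contributes $O(H^{-b}P^{-2b+\eps})$. The terms with $t\ge m+1$ are $O(H^{-b}\Psi^{m+1})$; this follows from \eqref{3.4} when $t=m+1$, and from the bound on $\Psi$ otherwise. They therefore contribute no more.

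Where $\Psi>H^{-b}$, we fix $W$ and discard the factors that link $W$ to the other columns. The average of the integrand over these columns is then at most $g_Wp_{s-m-1}$. By Lemma~\ref{L3.2} and \eqref{3.4} we have $p_{s-m-1}\ll\Psi^{m+1}$ in this range. Lemma~\ref{L3.3} again gives a contribution $O(H^{-b}P^{-2b+\eps})$.

It follows from \eqref{3.5} and Markov's inequality that $Z(X)\le H^{n-b}P^{-2b+\eps}$ for all but $o(P^{ms})$ elements of $\cal X(P)$. On the other hand, the lattice $I_2(L_X)$ has rank $n-b$, and its determinant is $\asymp P^{2b}$ by \eqref{2.5}. Thus
\begin{align*}
 Z(X)\gg\prod_{i=1}^{n-b-1}\frac{H}{\lambda_i}\gg H^{n-b-1}P^{-2b}\lambda(I_2(L_X)).
\end{align*}
Comparing the two bounds gives the theorem.
\end{proof}

In case (ii) of Theorem~\ref{T1.1} the linear equations will suffice.

\begin{lem}\label{L3.4}
If $s>2m$, then $\lambda(I_1(L_X))\le P^{m/(s-m)+\eps}$ for all but $o(P^{ms})$ of the matrices $X\in\cal X(P)$.
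\end{lem}

\begin{proof}
Let $U=P^{m/(s-m)-\eps}$. A primitive linear form $\ell$ with $|\ell|\le U$ vanishes at $O(P^{s-1}/|\ell|)$ integer vectors of length at most $P$. Hence only $O(P^{ms-m}U^{s-m})=o(P^{ms})$ matrices are annihilated by such a form. For the others, all $s-m$ minima of $I_1(L_X)$ exceed $U$, and their product is $O(P^m)$.
\end{proof}

\section{Pairs of linear spaces}

From now on we assume the hypotheses of Theorem~\ref{T1.1}. Put $h=2$ in case (i) and $h=1$ in case (ii), so that
\begin{align}\label{4.1}
 d_i\ge h+2\ge2h\qquad\text{and}\qquad\kappa-hm\le s-2m-1.
\end{align}
Let $E=E(A)$ tend to infinity with $E\le\log A$, and define $P$ and $\Pi$ by
\begin{align*}
 \Pi=\prod_{i=1}^R(AP^{d_i})^{r(d_i)}=A^rP^{m\kappa},\qquad E=P^{ms}/\Pi.
\end{align*}
The ratio $\log A/\log P$ tends to $m(s-\kappa)/r$, which is at least $(h+2)(s-\kappa)/\kappa$. This is at least $4/(s-1)$ in case (i), and exceeds $3m/(s-m)$ in case (ii). By Theorem~\ref{T3.1} and Lemma~\ref{L3.4} there is thus a $\delta>0$ such that
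\begin{align}\label{4.2}
 \lambda(I_h(L_X))\le A^{1/2-\delta}
\end{align}
for all but $o(P^{ms})$ of the matrices $X\in\cal X(P)$. We call such matrices \emph{good}, and we call a form \emph{short} if it has degree $h$ and norm at most $A^{1/2-\delta}$. On multiplying by monomials, we see that a good matrix has $\lambda(I_d(L_X))\ll A^{1/2-\delta}$ for every fixed $d\ge h$.

Let $\cal W=S'_{d_1}\oplus\dots\oplus S'_{d_R}$, and let $\Lambda_X$ be the kernel of $\rho_X\colon\cal V\to\cal W$. Let $\mu_A$ be the probability measure on $\cal V$ proportional to $e^{-\pi|\B F|^2/A^2}$, and write $\E_A$ for the corresponding mean value. By \eqref{2.1} and \eqref{2.5} we have $\mu_A(\Lambda_X)\asymp\Pi^{-1}$ for good $X$. Our counting function is
\begin{align*}
 N(\B F)=\#\{X\in\cal X(P)\text{ good}:\rho_X(\B F)=\B 0\}.
\end{align*}

To estimate its second moment we need some numerical information. Fix $d\in\{d_1,\dots,d_R\}$ and $1\le k\le m$. Let $n_l$ be the number of monomials of degree $d$ in $t_1,\dots,t_m$ that have degree $l$ in $t_1,\dots,t_k$, and put $u=n_2+\dots+n_d$.

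\begin{lem}\label{L4.1}
We have $n_1/2+u\ge kr(d)/m$ and $2u/k\le\kappa(d)-hm$.
\end{lem}

\begin{proof}
By symmetry, $\sum_lln_l=k\kappa(d)=kdr(d)/m$. The first claim follows on dividing by $d$ and comparing term by term. For the second, we have
\begin{align*}
 k\kappa(d)-2u=n_1+\sum_{l\ge3}(l-2)n_l.
\end{align*}
Both $n_1$ and $n_{d-1}$ are at least $k(m-k)$, and $n_d\ge\binom{k+2}{3}\ge k^2$. The right hand side is therefore at least $n_1+n_d\ge km$. If $d\ge4$, it is at least $n_1+n_{d-1}+2n_d\ge2km$.
\end{proof}

Consider two good matrices $X,X'$ with row spaces $L\ne L'$, and define $k$ and $\Theta$ by
\begin{align*}
 \dim(L+L')=m+k,\qquad\Theta=P^{m+k}/\cal D(L+L').
\end{align*}
Note that $\Theta\gg1$. We call the pair \emph{transversal} if $k=m$. Let $\Gamma_d\subset I_d(L)\cap I_d(L')$ be the lattice generated by the products of a short form in $I_h(L)$, a short form in $I_h(L')$ and a monomial of degree $d-2h$. It spans the part of degree $d$ of the product ideal $I(L)I(L')$, and
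\begin{align}\label{4.3}
 \lambda(\Gamma_d)\ll A^{1-2\delta}.
\end{align}

\begin{lem}\label{L4.2}
As $F$ runs over the elements of $I_d(L)$ of norm $O(A)$, the restriction $\rho_{X'}(F)$ takes
\begin{align*}
 \gg(AP^d)^{kr(d)/m}\,\Theta^{hm-\kappa(d)}
\end{align*}
distinct values.
\end{lem}

\begin{proof}
The ideal $J=\rho_{X'}(I(L))$ of $\Q[\B t]$ is generated by $k$ independent linear forms. In degree $d$, the spaces $J/J^2$ and $J^2$ thus have dimensions $n_1$ and $u$. We produce values in each of them separately.

The part of degree $d$ of $J$ is spanned by products $\rho_{X'}(q)\B t^{\alpha}$, where $q\in I_h(L)$ is short and $\B t^\alpha$ is a monomial of degree $d-h$. Choose $n_1$ of these, say $\rho_{X'}(q_i)\B t^{\alpha_i}$, that form a basis modulo $J^2$. Let $c_i$ be integers with $|c_i|\le A^{1/2}P^{d-h}$. Since $X'$ is primitive, we have $c_i\B t^{\alpha_i}=\rho_{X'}(G_i)$ for some $G_i\in S_{d-h}$. As $d-h\ge h$, we have $\lambda(I_{d-h}(L'))\ll A^{1/2}$. By \eqref{2.6} we may therefore reduce $G_i$ modulo $I_{d-h}(L')$ so as to arrange that $|G_i|\ll A^{1/2}$. The forms $\sum q_iG_i$ lie in $I_d(L)$ and have norm $O(A)$. Their restrictions fill at least
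\begin{align}\label{4.4}
 (A^{1/2}P^{d-h})^{n_1}\ge(AP^d)^{n_1/2}
\end{align}
classes modulo $J^2$.

Next, project $I_1(L)$ orthogonally along $I_1(L+L')_\R$. The image has rank $k$ and determinant $\cal D(L)/\cal D(L+L')\asymp\Theta P^{-k}$. We can thus find $\ell_1,\dots,\ell_k\in I_1(L)$ whose projections $\ell_a^0$ form a basis of the image and satisfy
\begin{align*}
 |\ell_1^0|\cdots|\ell_k^0|\ll\Theta P^{-k}.
\end{align*}
The forms $\rho_{X'}(\ell_a)$ generate $J$. Order the pairs $a\le a'$ lexicographically, and filter $J^2$ by adjoining the generators $\rho_{X'}(\ell_a\ell_{a'})$ in this order. This yields a basis for the part of degree $d$ of $J^2$ that consists of $u$ elements $\rho_{X'}(\ell_a\ell_{a'})\B t^\alpha$, with $\B t^\alpha$ of degree $d-2$. The dimensions of the graded pieces depend only on $m$, $k$ and $d$. The same is therefore true of the number $w_a$ of times that $\ell_a$ is used, and $\sum w_a=2u$. We take the geometric mean over the $k$ cyclic relabellings of the $\ell_a$, and find that for one of them
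\begin{align}\label{4.5}
 \prod_{a=1}^k|\ell_a^0|^{w_a}\le\big(|\ell_1^0|\cdots|\ell_k^0|\big)^{2u/k}\ll\Theta^{2u/k}P^{-2u}.
\end{align}

Lift each basis element to $f=\ell_a\ell_{a'}G\in I_d(L)$, where $G\in S_{d-2}$ and $\rho_{X'}(G)=\B t^\alpha$. By \eqref{2.6} there is a real form $G^0$ with the same restriction and $|G^0|\ll P^{2-d}$. The forms $\ell_a$ and $\ell_a^0$ vanish on $L$, while $\ell_a-\ell_a^0$ and $G-G^0$ vanish on $L'$. Hence $f-\ell_a^0\ell_{a'}^0G^0$ lies in $(\Gamma_d)_\R$. The distance from $f$ to this space is thus $O(\eta_f)$, where $\eta_f=|\ell_a^0||\ell_{a'}^0|P^{2-d}$.

Consider the integral combinations $\sum c_ff$ with $|c_f|\le A/\eta_f$. Their restrictions are distinct elements of $J^2$. By \eqref{4.5}, their number is at least
\begin{align}\label{4.6}
 \prod_fA/\eta_f\gg(AP^d)^u\Theta^{-2u/k}.
\end{align}
Each of them lies within $O(A)$ of $(\Gamma_d)_\R$. By \eqref{4.3} we can reduce its norm to $O(A)$ by subtracting an element of $\Gamma_d$, and this changes neither of its restrictions to $L$ and $L'$.

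The sums of a form of the first kind and a form of the second kind have distinct restrictions. The lemma now follows from \eqref{4.4}, \eqref{4.6} and Lemma~\ref{L4.1}.
\end{proof}

We apply this to each of the $R$ degrees and recall \eqref{4.1}. It follows that $\gg\Pi^{k/m}\Theta^{-(s-2m-1)}$ cosets of $\Lambda_X\cap\Lambda_{X'}$ in $\Lambda_X$ contain a vector of norm $O(A)$. Hence \eqref{2.2} gives
\begin{align}\label{4.7}
 \mu_A(\Lambda_X\cap\Lambda_{X'})\ll\Pi^{-1-k/m}\Theta^{s-2m-1}.
\end{align}
By Lemma~\ref{L2.1}, there are $O(P^{(m+k)s}T^{2m-s})$ pairs with a given $k$ and $T\le\Theta<2T$. A dyadic summation therefore shows that, for each $1\le k\le m$,
\begin{align}\label{4.8}
 \sum_{\Theta\ge T}\mu_A(\Lambda_X\cap\Lambda_{X'})\ll E^{1+k/m}T^{-1}.
\end{align}

For transversal pairs we can be more precise. Given real matrices $X,X'$, let $M$ be the matrix of the map $(\rho_X,\rho_{X'})\colon\cal V_\R\to\cal W_\R^2$ in the monomial bases, and put $C(X,X')=MM^t$. For a transversal pair of good matrices define
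\begin{align*}
 \Delta(X,X')=\iota(X,X')\det C(X/P,X'/P)^{-1/2},
\end{align*}
where $\iota(X,X')$ is the index of the image of $\cal V$ in $\cal W^2$.

\begin{lem}\label{L4.3}
With sums running over transversal pairs of good matrices, we have
\begin{align*}
 E^{-2}\,\E_AN^2=P^{-2ms}\sum\Delta(X,X')+o(1).
\end{align*}
Furthermore, $\Delta\ll\Theta^{s-2m-1}$ and $P^{-2ms}\sum_{\Theta\ge T}\Delta\ll T^{-1}$.
\end{lem}

\begin{proof}
If $L\cap L'=\{\B 0\}$, we may choose rational coordinates in which $L$ and $L'$ are complementary coordinate subspaces of $L+L'$. Inspecting monomials, one sees that $M$ has rank $2r$, and that $I(L)I(L')$ and $I(L)\cap I(L')$ agree in degrees at least two. Thus \eqref{4.3} gives $\lambda(\Lambda_X\cap\Lambda_{X'})\ll A^{1-2\delta}$. By \eqref{2.1} and \eqref{2.3},
\begin{align*}
 \mu_A(\Lambda_X\cap\Lambda_{X'})=\big(1+O(A^{-2\delta})\big)\Pi^{-2}\Delta(X,X').
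\end{align*}
The two upper bounds now follow from \eqref{4.7} and \eqref{4.8}. The pairs with $1\le k<m$ contribute $O(E^{2-1/m})$ to $\E_AN^2$, by \eqref{4.8}. Each space has $O(1)$ bases in $\cal X(P)$, so the pairs with $L=L'$ contribute $O(E)$. Both amounts are $o(E^2)$.
\end{proof}

\section{The variance}

We compare $N(\B F)/E$ with a truncated product of local densities. Equip $\Omega=\cal V_\R\times\prod_p(\cal V\otimes\Z_p)$ with the probability measure $\mu$ that is the product of $e^{-\pi|\B G|^2}\D\B G$ and the Haar measures. We map $\cal V$ to $\Omega$ by $\B F\mapsto(\B F/A,\B F)$, and so view functions on $\Omega$ as functions on $\cal V$. The measures $\mu_A$ converge weakly to $\mu$.

For $\tau>0$ and a positive integer $q$, put
\begin{align*}
 \phi_\tau(\B G)&=\tau^{-r}\int_{\cal B}e^{-\pi|\rho_X(\B G)|^2/\tau^2}\D X,\\
 \phi_q(\B F)&=q^r\vol\{X\in\cal P:\rho_X(\B F)\equiv\B 0\ (\mathrm{mod}\ q)\}.
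\end{align*}
Their product $\phi_{\tau,q}$ is a bounded continuous function on $\Omega$. For $X,X'$ in $\cal B$ and in $\cal P$, respectively, define
\begin{align*}
 \Delta_{\tau,\tau'}(X,X')&=\det\big(C(X,X')+\diag(\tau^2\mathrm{Id}_r,\tau'^2\mathrm{Id}_r)\big)^{-1/2},\\
 \Delta_q(X,X')&=\text{the index of the image of $(\rho_X,\rho_{X'})$ in $(\cal W/q\cal W)^2$}.
\end{align*}
The first of these is the density at the origin of the sum of the Gaussian vector $M\B G$ and an independent Gaussian vector with widths $\tau$ and $\tau'$. The second is $q^{2r}$ times the probability that $M\B F\equiv\B 0$ modulo $q$. It follows that, for $q\mid q'$,
\begin{align}\label{5.1}
 \int_\Omega\phi_{\tau,q}\,\phi_{\tau',q'}\D\mu=\iint_{\cal B^2}\Delta_{\tau,\tau'}\cdot\iint_{\cal P^2}\Delta_q.
\end{align}
Let $\mathfrak I(\tau,q)=\int\phi_{\tau,q}^2\D\mu$, and let $\mathfrak I$ be the supremum of these numbers. Observe that $\Delta_{\tau,\tau'}$ increases when $\tau$ or $\tau'$ decreases, and that $\Delta_q\le\Delta_{q'}$ when $q\mid q'$. Hence $\mathfrak I(\tau,q)\to\mathfrak I$ as $\tau\to0$ and $q\to\infty$ through the factorials.

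\begin{lem}\label{L5.1}
The number $\mathfrak I$ is finite, and $\limsup_{A\to\infty}E^{-2}\,\E_AN^2\le\mathfrak I$.
\end{lem}

\begin{proof}
Only $o(P^{2ms})$ pairs in $\cal X(P)^2$ fail to be good and transversal. By the equidistribution noted in \S2 we therefore have
\begin{align}\label{5.2}
 \mathfrak I(\tau,q)=\lim_{A\to\infty}P^{-2ms}\sum\Delta_{\tau,\tau}(X/P,X'/P)\,\Delta_q(X,X'),
\end{align}
where the sum is as in Lemma~\ref{L4.3}. Each term is at most $\Delta(X,X')$, so that lemma gives $\mathfrak I(\tau,q)\ll1$ uniformly in $\tau$ and $q$.

Now fix $T$ and consider the pairs with $\Theta<T$. They satisfy $\Delta\ll_T1$. The eigenvalues of $C(X/P,X'/P)$ are $O(1)$, so they are also $\gg_T1$, and $\iota\ll_T1$. We can thus choose $q$ and $\tau$, depending only on $T$, such that all these pairs have $\Delta_q=\iota$ and $\Delta\le(1+1/T)\Delta_{\tau,\tau}\Delta_q$. By \eqref{5.2} and Lemma~\ref{L4.3}, the upper limit in question is at most $(1+1/T)\mathfrak I+O(1/T)$. It remains to let $T\to\infty$.
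\end{proof}

\begin{thm}\label{T5.2}
For all $\tau$ and $q$ we have
\begin{align*}
 \limsup_{A\to\infty}\E_A\big(N/E-\phi_{\tau,q}\big)^2\le\mathfrak I-\mathfrak I(\tau,q).
\end{align*}
\end{thm}

\begin{proof}
Weak convergence gives $\E_A\phi_{\tau,q}^2\to\mathfrak I(\tau,q)$. In view of Lemma~\ref{L5.1}, it suffices to show that
\begin{align}\label{5.3}
 \liminf_{A\to\infty}E^{-1}\,\E_A(N\phi_{\tau,q})\ge\mathfrak I(\tau,q).
\end{align}
Let $X$ be good. Since $\rho_X$ is surjective, $\Lambda_X/q\Lambda_X$ is the kernel of $\rho_X$ modulo $q$. The mean value of $\phi_q$ on this group is $\int_{\cal P}\Delta_q(X,X')\D X'$. We apply \eqref{2.1} to each coset of $q\Lambda_X$ in $\Lambda_X$, with $f(\B G)=e^{-\pi|\B G|^2}\phi_\tau(\B G)$. Using \eqref{2.3} and the Gaussian interpretation of $\Delta_{0,\tau}$, we obtain
\begin{align*}
 \Pi\sum_{\B F\in\Lambda_X}\mu_A(\B F)\phi_{\tau,q}(\B F)=\int_{\cal B}\Delta_{0,\tau}(X/P,X')\D X'\int_{\cal P}\Delta_q(X,X')\D X'+o(1),
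\end{align*}
uniformly in $X$. Now sum over the good $X$ and use their equidistribution. As $\Delta_{0,\tau}\ge\Delta_{\tau,\tau}$, this gives \eqref{5.3}.
\end{proof}

\section{The local factors}

Let $\cal S_\infty\subset\cal V_\R$ and $\cal S_p\subset\cal V\otimes\Z_p$ be the sets of systems that vanish on an $m$-dimensional space over $\R$ and $\Q_p$, respectively. They are closed, since Grassmannians over local fields are compact. Their measures are $\sigma_\infty$ and $\sigma_p$; in the real case this is because $\cal S_\infty$ is a cone. Let $\cal S\subset\Omega$ be their product.

\begin{lem}\label{L6.1}
As $\tau\to0$ and $q\to\infty$ through the factorials, the functions $\phi_{\tau,q}$ converge in $L^2(\mu)$ to a function $\chi$ that is positive at almost every point of $\cal S$. Moreover, $\mu(\cal S)>0$, and the boundary of each set $\cal S_v$ has measure zero.
\end{lem}

\begin{proof}
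For $\tau'\le\tau$ and $q\mid q'$, the identity \eqref{5.1} gives
\begin{align*}
 \int_\Omega(\phi_{\tau',q'}-\phi_{\tau,q})^2\D\mu\le\mathfrak I(\tau',q')-\mathfrak I(\tau,q).
\end{align*}
Hence the limit $\chi$ exists. By the same argument the two factors converge separately, say $\phi_\tau\to\chi_\infty$ and $\phi_q\to\chi_{\mathrm f}$. The functions $\phi_q$ form a martingale, and $\chi_{\mathrm f}=\prod_p\chi_p$ almost everywhere, where
\begin{align*}
 \chi_p(\B F)=\lim_{j\to\infty}p^{jr}\vol\{X\in\cal P_p:\rho_X(\B F)\equiv\B 0\ (\mathrm{mod}\ p^j)\}.
\end{align*}
The functions $\tilde\chi_p=\chi_p/\vol\cal P_p$ are independent and have mean one. Since $\chi_{\mathrm f}$ is square-integrable, the product of their second moments converges, and so their variances are summable. Therefore $\sum(\tilde\chi_p-1)$ and $\sum(\tilde\chi_p-1)^2$ converge almost everywhere. It follows that, outside a null set, $\chi$ vanishes only where one of the factors $\chi_v$ does.

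The pairs $(\B F,X)$ with $X$ of rank $m$ and $\rho_X(\B F)=\B 0$ form a vector bundle over the variety of such $X$. We apply generic smoothness to its projection to $\B F$. This provides a non-zero polynomial $\mathfrak d$ with rational coefficients such that, whenever $\mathfrak d(\B F)\ne0$, the map $X\mapsto\rho_X(\B F)$ is a submersion at each of its zeros of rank $m$.

Suppose that $\B F\in\cal S_v$ and $\mathfrak d(\B F)\ne0$. The space on which $\B F$ vanishes has a basis in the interior of $\cal B$ or in $\cal P_p$, as appropriate. By the implicit function theorem, the truncated densities at $v$ are then bounded away from zero, and $\B F$ is an interior point of $\cal S_v$. This proves that $\chi>0$ almost everywhere on $\cal S$, and that the boundary of $\cal S_v$ lies in the null set $\mathfrak d=0$.

Finally, by compactness $\chi_v$ vanishes almost everywhere outside $\cal S_v$. Thus $\chi$ is supported on $\cal S$. Since $\int\chi^2\D\mu=\mathfrak I>0$, we conclude that $\mu(\cal S)>0$.
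\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1.1} and \ref{T1.2}]
Let $\cal S(z)\subset\Omega$ be the closed set defined by the conditions $\cal S_v$ for $v=\infty$ and for the primes up to $z$. Let $\eta>0$. If $N(\B F)=0$, then either $\phi_{\tau,q}(\B F)\le\eta$ or $|N(\B F)/E-\phi_{\tau,q}(\B F)|>\eta$. By weak convergence and Theorem~\ref{T5.2},
\begin{align*}
 \limsup_{A\to\infty}\mu_A\{\B F\in\cal S(z):N(\B F)=0\}\le\mu\big(\cal S(z)\cap\{\phi_{\tau,q}\le\eta\}\big)+\frac{\mathfrak I-\mathfrak I(\tau,q)}{\eta^2}.
\end{align*}
We let $\tau\to0$ and $q\to\infty$, and afterwards $\eta\to0$. By Lemma~\ref{L6.1}, the left hand side is at most $\mu(\cal S(z)\setminus\cal S)$. The uniform probability measure on the systems with $|\B F|\le A$ is bounded by a constant multiple of $\mu_A$. Therefore
\begin{align}\label{6.1}
 \limsup_{A\to\infty}A^{-\nu}\#\{\B F\in\cal S(z):|\B F|\le A,\ N(\B F)=0\}\ll\mu(\cal S(z)\setminus\cal S),
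\end{align}
and the right hand side tends to zero as $z\to\infty$.

Every locally soluble system lies in $\cal S(z)$. By Lemma~\ref{L6.1}, the integral systems in $\cal S(z)$ have density $\sigma_\infty\prod_{p\le z}\sigma_p$, and this tends to $\mu(\cal S)>0$. Together with \eqref{6.1}, this proves Theorem~\ref{T1.1}.

If $N(\B F)>0$, then $\B F$ vanishes on a rational space $L$ with
\begin{align*}
 \cal D(L)\le P^m=(EA^r)^{1/(s-\kappa)}.
\end{align*}
The first assertion of Theorem~\ref{T1.2} follows on taking $E=\min\{\xi(A),\log A\}$.

For the second assertion, suppose that $s\ge\kappa+r$ and put $B=\xi(A)^{-1}A^{r/(s-\kappa)}$, so that $B\le A$ for large $A$. If $\cal D(L)\le B$, then $\lambda(I_1(L))\ll\cal D(L)\le A$, and hence $\lambda(I_{d_i}(L))\ll A$ for every $i$. By \eqref{2.5}, there are $O(A^{\nu-r}\cal D(L)^{-\kappa})$ systems with $|\B F|\le A$ that vanish on $L$. Summing over $L$ with Schmidt's estimate, we obtain $O(A^{\nu-r}B^{s-\kappa})=o(A^\nu)$ systems in all.
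\end{proof}

\end{document}
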